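\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{On $p$-adic $L$-functions of modular forms and their non-vanishing at non-critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Rohrlich's non-vanishing theorem for the $p$-adic $L$-function of a newform outside its range of interpolation. At any given non-critical point, and for $\ell\in\{2,3\}$ different from $p$, all but finitely many twists by characters of $\ell$-power conductor are non-zero. For the other primes $\ell\ne p$ we obtain a positive proportion of the twists. We also show that the number of non-zero twists of prime conductor $q$ tends to infinity with $q$. The form need not be ordinary, and nothing is assumed about its residual Galois representation.
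\end{abstract}

\section{Introduction}

The $p$-adic $L$-function of a newform $f$ of weight $k\ge 2$ is a function on the continuous characters $\kappa$ of $\Z_p^\times$. At the critical characters it interpolates complex $L$-values. At the non-critical integers, Perrin-Riou's $p$-adic Beilinson conjecture \cite{PR} expresses it by $p$-adic regulators (see \cite{Br,BD} for weight $2$ and \cite{AC} for computations). Whether these non-critical values are non-zero is an open problem, of the same kind as the non-vanishing of $\zeta_p(3)$. There is no convergent Euler product and no complex value to compare them with.

At the critical characters much is known after twisting. By Rohrlich's theorem \cite{Ro1,Ro2}, the central value of $L(f\otimes\chi,s)$ is non-zero for all but finitely many characters $\chi$ of $\ell$-power conductor. For Kubota--Leopoldt functions, the same statement at an arbitrary point follows from Washington's theorem \cite{Wa}. For a cusp form one can argue by congruences in this way when the $p$-adic $L$-function is a bounded measure, that is, in the ordinary case. One then needs to know that the critical values are non-zero modulo $p$.

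Our main result (Theorem \ref{thm:power}) is the analogue of Rohrlich's theorem at every non-critical character $\kappa$, for $\ell=2$ and $\ell=3$. If $\ell\ne p$, then
\[ L_p(f\otimes\chi,\kappa)\ne0 \]
for all but finitely many $\chi$ of $\ell$-power conductor. This applies, for instance, to every elliptic curve over $\Q$ at every prime of good or multiplicative reduction, supersingular primes included. For $\ell\ge5$ we prove less, namely non-vanishing for at least one character in each group of $(\ell-1)/2$. Our second result (Theorem \ref{thm:prime}) gives non-zero twists of every large prime conductor. The relation to earlier work is discussed in Remark \ref{rem:comp}.

Both results are proved by passing to a $p$-adic limit of the conductors. Along suitable sequences of cusps $y/q$, the additive twist of the $p$-adic $L$-value is a sum of two power series in $q$. If it vanishes infinitely often, the two series are negatives of each other. We show that this is incompatible with their domains of convergence.

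\paragraph{Notation}
Let $p$ be any prime. We fix embeddings of $\overline{\Q}$ into $\C$ and $\overline{\Q}_p$, and normalize $v_p(p)=1$, $|p|=p^{-1}$. Let $N$ be prime to $p$, let $\psi$ be a character mod $N$, and let $f=\sum a_ne^{2\pi inz}$ be a newform of weight $k\ge2$, level $N$ or $Np$, and character $\psi$. In level $N$, let $\alpha$ be a root of $X^2-a_pX+\psi(p)p^{k-1}$ with $v_p(\alpha)<k-1$, and put
\[ f_\alpha(z)=f(z)-\psi(p)p^{k-1}\alpha^{-1}f(pz). \]
In level $Np$ we put $\alpha=a_p$ and $f_\alpha=f$; then $v_p(\alpha)=(k-2)/2$.

Let $\kappa:\Z_p^\times\to\overline{\Q}_p^\times$ be a continuous character. We extend it by zero to $\Z_p$. It is locally analytic, and we call $\wt(\kappa)=\kappa'(1)$ its weight. We say that $\kappa$ is \emph{non-critical} if
\[ \wt(\kappa)\notin\{0,1,\dots,k-2\}. \]
We put $\kappa^*(x)=x^{k-2}\kappa(x)^{-1}$ for $x\in\Z_p^\times$.

We write $L_p(f,\alpha,\kappa)$ for the $p$-adic $L$-function of \cite[Chapter I]{MTT}, in which $\kappa(x)=x^{n-1}$ corresponds to the point $s=n$. Its zeros do not depend on the choice of periods. For a primitive character $\chi$ of conductor prime to $p$, let $f\otimes\chi$ be the twisted newform. We abbreviate
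\[ L_p(f\otimes\chi,\kappa)=L_p(f\otimes\chi,\chi(p)\alpha,\kappa). \]
The letter $E$ denotes a sufficiently large finite extension of $\Q_p$ containing $\alpha$ and the values of $\kappa$. It never depends on $\chi$.

\section{Construction of $p$-adic additive twists}

In this section we write $L_p(f\otimes\chi,\kappa)$ as a character sum of one function on the cusps. We use the overconvergent modular symbols of \cite{PS}.

\subsection{Modular symbols and the $U_p$-operator}

Let $\cA_n$ be the Banach space of functions $\Z_p\to E$ which are analytic on each coset of $p^n\Z_p$. Let $\cD$ be the continuous dual of $\cA=\varinjlim\cA_n$. Let $\Sigma$ be the monoid of matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{GL}_2(\Q)$ with $p$-integral entries, $p\mid c$ and $p\nmid d$. It acts on $h\in\cA$ and $\mu\in\cD$ by
\[ (h|\gamma)(z)=(cz+d)^{k-2}\,h\Bigl(\frac{az+b}{cz+d}\Bigr),\qquad (\gamma\mu)(h)=\mu(h|\gamma). \]
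A \emph{symbol} is a family of distributions $\Psi\{r,r'\}\in\cD$, indexed by $r,r'\in\mathbb{P}^1(\Q)$, such that $\Psi\{r,r'\}+\Psi\{r',r''\}=\Psi\{r,r''\}$. The monoid $\Sigma$ acts on symbols by
\[ (\gamma\Psi)\{r,r'\}=\gamma\bigl(\Psi\{\gamma^{-1}r,\gamma^{-1}r'\}\bigr). \]
For a group $\Gamma\subset\Gamma_0(p)$, let $\Symb_\Gamma(\cD)$ be the space of $\Gamma$-invariant symbols. These conventions agree with those of \cite{PS} after taking adjugate matrices and replacing $z$ by $-z$. We put
\[ \tau_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\delta_m=\begin{pmatrix}1&0\\0&m\end{pmatrix},\quad
\iota=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad
U_p=\sum_{b=0}^{p-1}\begin{pmatrix}p&b\\0&1\end{pmatrix}, \]
the last sum being a sum of operators.

Let $\rho(\Psi)$ be the restriction of $\Psi$ to polynomials $P$ of degree at most $k-2$. It is a classical modular symbol. A cusp form $g$ of weight $k$ defines the classical symbols
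\[ \varphi_g\{r,r'\}(P)=2\pi i\int_r^{r'}g(z)P(z)\,dz,\qquad
\varphi_g^\pm=\tfrac12(\varphi_g\pm\iota\varphi_g). \]
A change of variable gives, for $m>0$,
\begin{equation}\label{eq:classical}
\tau_{-x}\varphi_g=\varphi_{g(z+x)},\qquad \delta_m\varphi_g=m^{k-1}\varphi_{g(mz)}.
\end{equation}

We quote three known facts. They hold for every pair $(f,\alpha)$ as in the Notation.
\begin{enumerate}[(A)]
\item There are periods $\Omega^\pm\in\C^\times$ such that $\varphi^\pm_{f_\alpha}/\Omega^\pm$ is defined over a number field \cite{Sh2}. We take $E$ to contain this field.
\item There is a unique $\Phi^\pm\in\Symb_{\Gamma_1(N)\cap\Gamma_0(p)}(\cD)$ with $U_p\Phi^\pm=\alpha\Phi^\pm$ and $\rho(\Phi^\pm)=\varphi^\pm_{f_\alpha}/\Omega^\pm$. Up to a non-zero factor, $L_p(f,\alpha,\kappa)$ equals $\Phi^\epsilon\{\infty,0\}(\kappa)$ with $\epsilon=\kappa(-1)$. This is Stevens' control theorem together with \cite[Proposition 6.3]{PS}.
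\item Let $f^*=\sum\overline{a}_ne^{2\pi inz}$. By the functional equation \cite[\S I.17]{MTT}, $L_p(f,\alpha,\kappa)=0$ if and only if $L_p(f^*,\alpha/\psi(p),\kappa^*)=0$.
\end{enumerate}
The uniqueness in (B) implies $\iota\Phi^\pm=\pm\Phi^\pm$.

\subsection{Additive twists and twisted $L$-values}

For a symbol $\Psi$ and a $p$-integral rational number $r$, we define
\[ \lambda_\Psi(r)=\Psi\{\infty,r\}\bigl(\kappa(z-r)\bigr)\in E. \]
For $p$-integral $x$ and $p\nmid m$, the definitions give
\begin{equation}\label{eq:rules}
\begin{gathered}
\lambda_{\tau_{-x}\Psi}(r)=\lambda_\Psi(r+x),\qquad
\lambda_{\iota\Psi}(r)=\kappa(-1)\lambda_\Psi(-r),\\
\lambda_{\delta_m\Psi}(r)=\kappa^*(m)\lambda_\Psi(mr).
\end{gathered}
\end{equation}
In particular $\lambda^\epsilon:=\lambda_{\Phi^\epsilon}$ has period $1$, and $\lambda^\epsilon(-r)=\epsilon\kappa(-1)\lambda^\epsilon(r)$.

\begin{Prop}\label{prop:birch}
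Let $\chi$ be primitive of conductor $q$, where $q$ is prime to $Np$ or is a sufficiently high power of a prime $\ell\ne p$. Put $\epsilon=\chi(-1)\kappa(-1)$. Then $L_p(f\otimes\chi,\kappa)$ is a non-zero multiple of
\begin{equation}\label{eq:birch}
\sum_{a\bmod q}\overline{\chi}(a)\,\lambda^\epsilon(a/q).
\end{equation}
\end{Prop}

\begin{proof}
The condition on $q$ ensures that $f\otimes\chi=\sum\chi(n)a_ne^{2\pi inz}$. The symbol $\Phi_\chi=\sum_a\overline{\chi}(a)\tau_{-a/q}\Phi^\epsilon$ is invariant under $\Gamma_1(Nq^2)\cap\Gamma_0(p)$. From $U_p\tau_x=\tau_{px}U_p$ and $\iota\tau_x=\tau_{-x}\iota$ we get
\[ U_p\Phi_\chi=\chi(p)\alpha\,\Phi_\chi,\qquad \iota\Phi_\chi=\kappa(-1)\Phi_\chi. \]
By (\ref{eq:classical}), $\rho(\Phi_\chi)$ is a Gauss sum times $\varphi_g^{\kappa(-1)}/\Omega^\epsilon$, where $g=(f\otimes\chi)_{\chi(p)\alpha}$. The uniqueness of the lift in (B) holds in every tame level. Hence $\Phi_\chi$ is a non-zero multiple of the symbol which (B) attaches to $f\otimes\chi$. Finally, $\Phi_\chi\{\infty,0\}(\kappa)=\lambda_{\Phi_\chi}(0)$ equals (\ref{eq:birch}) by (\ref{eq:rules}).
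\end{proof}

We call a symbol $\Psi$ \emph{degenerate} if there is an integer $L'\ge1$ such that $\Psi\{\infty,a/c\}=0$ for every reduced fraction $a/c$ with $L'\mid c$.

\begin{Lem}\label{lem:nondeg}
Let $m>1$ be prime to $p$ and let $\epsilon=\pm1$. The following symbols are invariant under $\Gamma_1(Npm^2)$ and are not degenerate.
\begin{enumerate}[$(1)$]
\item $\Psi=\sum_{j\bmod m}\zeta^{-j}\tau_{-j/m}\Phi^\epsilon$, where we assume $\zeta=e^{2\pi i/m}\in E$.
\item $\Psi=\Phi^\epsilon-b\,\delta_m\Phi^\epsilon$, where $b\in E$ is arbitrary.
\end{enumerate}
\end{Lem}

\begin{proof}
For $\beta=\tau_{-j/m}$ or $\delta_m$ we have $\beta^{-1}\Gamma_1(Npm^2)\beta\subset\Gamma_1(Np)$, which gives the invariance. If $\Psi$ is degenerate, then the cocycle $\gamma\mapsto\rho(\Psi)\{\infty,\gamma\infty\}$ vanishes on $\Gamma=\Gamma_1(L')$ for some multiple $L'$ of $Npm^2$.

The Eichler--Shimura map from $S_k(\Gamma)\oplus\overline{S_k(\Gamma)}$ to the first cohomology of $\Gamma$ is injective \cite[Theorem 8.4]{Sh1}. The symbol $\iota\varphi_{f_\alpha}$ comes from the antiholomorphic form $f_\alpha(-\overline{z})$. So the holomorphic component of the class of $\rho(\Phi^\epsilon)$ is a non-zero multiple of $f_\alpha$. The matrices $\beta$ have positive determinant and preserve the two components.

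In case (1), by (\ref{eq:classical}), the holomorphic component of $\rho(\Psi)$ is a non-zero multiple of $\sum_j\zeta^{-j}f_\alpha(z+j/m)$. The first Fourier coefficient of this form is $m$, so the class of $\rho(\Psi)$ is non-zero.

In case (2), $f_\alpha(z)$ and $f_\alpha(mz)$ are linearly independent. Hence the classes of $\rho(\Phi^\epsilon)$ and $\rho(\delta_m\Phi^\epsilon)$ are linearly independent over $\C$. They are defined over a number field, so they are also independent over $E$. Again the class of $\rho(\Psi)$ is non-zero.
\end{proof}

\section{$p$-Adic limits of cusps and their additive twists}

The following proposition is the main step. It makes no use of Hecke operators.

\begin{Prop}\label{prop:limit}
Assume that $\wt(\kappa)$ is not a non-negative integer. Let $p\mid L$ and $\Psi\in\Symb_{\Gamma_1(L)}(\cD)$. Let $m\ge1$ be prime to $p$ and let $y_*$ be prime to $m$. Let $\cQ$ be an infinite set of positive integers prime to $p$, such that any prime dividing infinitely many elements of $\cQ$ divides $m$. Suppose that
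\begin{equation}\label{eq:hyp}
\lambda_\Psi(y/q)=0\quad\text{whenever}\quad q\in\cQ,\ \ y\equiv y_*\bmod m,\ \ (y,q)=1.
\end{equation}
Then $\Psi$ is degenerate.
\end{Prop}

For the proof we need a property of the moments of a distribution on the units.

\begin{Lem}\label{lem:moments}
Suppose that $s\in E$ is not a non-negative integer. Let $\nu$ be a locally analytic distribution on $\Z_p^\times$. If $\binom{s}{i}\nu(x^i)\to0$ as $i\to\infty$, then $\nu=0$.
\end{Lem}

\begin{proof}
We begin by showing that
\begin{equation}\label{eq:digits}
\Bigl|\binom{s}{p^n}\Bigr|\ge1\quad\text{for infinitely many }n.
\end{equation}
If $s\in\Z_p$, then $\binom{s}{p^n}$ is congruent mod $p$ to the $n$-th digit of $s$, by Lucas' theorem. Infinitely many digits are non-zero by our assumption. If $s\notin\Z_p$, then the points of $\Z_p$ at minimal distance from $s$ form a non-empty open set. Choose one of them, $s_1$, which is not a non-negative integer. Then $|s_1-j|\le|s-j|$ for all $j\in\Z$, so $|\binom{s}{i}|\ge|\binom{s_1}{i}|$ for all $i$. Thus (\ref{eq:digits}) holds in both cases.

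Fix $i\ge0$. We have
\[ \binom{s}{p^n+i}=\binom{s}{p^n}\prod_{j=0}^{i-1}\frac{s-p^n-j}{p^n+j+1}, \]
and the product tends to $\binom{s}{i}\ne0$ as $n\to\infty$. Hence $\nu(x^{p^n+i})\to0$ along the integers $n$ in (\ref{eq:digits}).

On the other hand, as functions on $\Z_p^\times$ extended by zero, the $x^{p^n}$ converge in $\cA_2$. The limit $\omega(x)$ is the Teichm\"uller lift of $x\bmod p$. Therefore $\nu(\omega(x)x^i)=0$ for every $i\ge0$. Polynomials are dense in $\cA$ by \cite{Am}, and $\omega$ is locally constant without zeros on $\Z_p^\times$. So $\nu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Put $s=\wt(\kappa)$ and $B=p^{1/(p-1)}\max(1,|s|)$. Both $|\binom{s}{i}|$ and $|\binom{k-2-s}{i}|$ are at most $B^i$. Choose an integer $A\ge1$ such that $Bp^{-A}<1$ and
\begin{equation}\label{eq:binom}
\kappa(1+x)=\sum_{i\ge0}\binom{s}{i}x^i,\qquad
\kappa^*(1+x)=\sum_{i\ge0}\binom{k-2-s}{i}x^i
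\end{equation}
for $x\in p^A\Z_p$. Let $a/c$ be a reduced fraction with $Lp^A\mid c$, and put $\mu=\Psi\{\infty,a/c\}$. We shall prove that $\mu=0$.

\medskip
\emph{Step 1: a sequence of cusps.}
By compactness there is $\widehat{q}\in\widehat{\Z}$ such that, for every $M\ge1$, infinitely many $q\in\cQ$ satisfy $q\equiv\widehat{q}\bmod M$. Fix an integer $b\equiv y_*\bmod m$. Its class mod $p$ can be prescribed freely. Choose an integer $d$ with
\[ d\equiv cb-a\widehat{q}\pmod{cmp}. \]
Since $p\mid c$ and $a\widehat{q}$ is a unit mod $p$, we have $p\nmid d$. Let $\cQ'$ be the infinite set of $q\in\cQ$ with $q\equiv\widehat{q}\bmod cdmp$. For $q\in\cQ'$, the number
\[ y(q)=\frac{d+aq}{c} \]
is an integer congruent to $b$ mod $mp$. A prime dividing both $y(q)$ and $q$ divides $d$ and does not divide $m$. Each such prime divides only finitely many elements of $\cQ$. After removing finitely many elements from $\cQ'$, we may assume that $(y(q),q)=1$. Then (\ref{eq:hyp}) applies to all the cusps $y(q)/q$ with $q\in\cQ'$.

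These cusps lie in one orbit of the stabilizer of $a/c$. To see this, fix $q_0\in\cQ'$ and $y_0=y(q_0)$. For $t\in\Z_p$ put
\[ u_t=\begin{pmatrix}1+tac&-ta^2\\tc^2&1-tac\end{pmatrix},\qquad
\begin{pmatrix}y_t\\q_t\end{pmatrix}=u_t\begin{pmatrix}y_0\\q_0\end{pmatrix}
=\begin{pmatrix}y_0+tad\\q_0+tcd\end{pmatrix}. \]
We have $cy_t-aq_t=d$ for all $t$. For $t\in\Z$, the matrix $u_t$ belongs to $\Gamma_1(L)$ and fixes $a/c$. The set $T=\{(q-q_0)/(cd)\mid q\in\cQ'\}$ is an infinite subset of $p\Z$. For $t\in T$ we have $q_t\in\cQ'$ and $y_t=y(q_t)$, and hence
\begin{equation}\label{eq:zeros}
\lambda_\Psi(y_t/q_t)=0\qquad(t\in T).
\end{equation}

\medskip
\emph{Step 2: interpolation in $t$.}
Put $\mu'=\Psi\{a/c,y_0/q_0\}$. For $t\in\Z$, the invariance of $\Psi$ gives
\[ \Psi\{\infty,y_t/q_t\}=\mu+u_t\mu'. \]
The automorphy factor of $u_t$ at $z\in\Z_p$ is $J=1+tc(cz-a)\in1+p^A\Z_p$. Since $\det u_t=1$, we have $q_t\cdot u_t(z)-y_t=(q_0z-y_0)/J$. Evaluating on the function $\kappa(q_tz-y_t)$, we obtain
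\begin{equation}\label{eq:FG}
\kappa(q_t)\,\lambda_\Psi(y_t/q_t)=F(t)+G(t),
\end{equation}
where
\begin{align*}
F(t)&=\mu\bigl(\kappa(q_tz-y_t)\bigr),\\
G(t)&=\mu'\bigl(\kappa(q_0z-y_0)\,\kappa^*(1+tc(cz-a))\bigr).
\end{align*}
Both functions are defined for all $t\in\Z_p$.

The functions $\kappa(q_0z-y_0)(cz-a)^i$, $i\ge0$, form a bounded subset of some $\cA_n$. By (\ref{eq:binom}) we therefore have
\begin{equation}\label{eq:G}
G(t)=\sum_{i\ge0}\binom{k-2-s}{i}c^i\,\mu'\bigl(\kappa(q_0z-y_0)(cz-a)^i\bigr)\,t^i\qquad(t\in\Z_p).
\end{equation}
The coefficients tend to $0$, because $B|c|<1$. The same is then true of the Taylor coefficients of $G$ at any point of $\Z_p$.

Let $t'\in p\Z_p$ be an accumulation point of $T$. We expand $F$ at $t'$. Put
\[ X(z)=q_{t'}z-y_{t'},\qquad
U=\{z\in\Z_p\mid X(z)\in\Z_p^\times\},\qquad
W(z)=\frac{d(cz-a)}{X(z)}. \]
Thus $U$ is the complement in $\Z_p$ of the residue class $b/\widehat{q}\bmod p$. The M\"obius transformation $W$ has $p$-integral coefficients and unit determinant $-d^2$, so it permutes the residue discs of $\mathbb{P}^1(\Q_p)$. It sends the disc of $\infty$ to that of $0$, and the disc of $b/\widehat{q}$ to that of $\infty$. Hence $W$ is a bi-analytic bijection from $U$ to $\Z_p^\times$. Define a distribution $\nu$ on $\Z_p^\times$ by
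\[ \nu(\phi)=\int_U\kappa(X(z))\,\phi(W(z))\,d\mu(z). \]
Let $h\in p^A\Z_p$. The function $q_{t'+h}z-y_{t'+h}=X(z)+hd(cz-a)$ is a unit exactly on $U$, and there it equals $X(z)(1+hW(z))$. The functions $\kappa(X)W^i$ on $U$ are bounded in some $\cA_n$. So (\ref{eq:binom}) gives
\begin{equation}\label{eq:F}
F(t'+h)=\sum_{i\ge0}\binom{s}{i}\nu(x^i)\,h^i\qquad(h\in p^A\Z_p).
\end{equation}

\medskip
\emph{Step 3: comparison of the coefficients.}
The function $F(t'+h)+G(t'+h)$ is a convergent power series on $p^A\Z_p$. By (\ref{eq:zeros}) and (\ref{eq:FG}) its zeros accumulate at $0$, so it is the zero series. Consequently the coefficients in (\ref{eq:F}) are the negatives of the Taylor coefficients of $G$ at $t'$, and they tend to $0$.

Lemma \ref{lem:moments} now shows that $\nu=0$. In other words, $\mu$ vanishes outside the residue class $b/\widehat{q}\bmod p$. Neither $\mu$ nor $\widehat{q}$ depends on $b$. Applying this once with $b\equiv0$ and once with $b\equiv1\bmod p$, we get $\mu=0$.
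\end{proof}

\begin{Rem}
Interpolating a sequence and using the accumulation of its zeros is the method of Skolem, Mahler and Lech \cite{Le}. Splitting a path at an auxiliary cusp, as in (\ref{eq:FG}), also underlies the reciprocity laws for complex additive twists (see \cite{No}). The assumption on $\kappa$ enters only through Lemma \ref{lem:moments}. For a critical character, both (\ref{eq:G}) and (\ref{eq:F}) are polynomials.
\end{Rem}

\section{Non-vanishing of twisted $p$-adic $L$-values}

Let $\kappa$ be non-critical. If $\wt(\kappa)$ is a non-negative integer, then it is at least $k-1$, and $\wt(\kappa^*)=k-2-\wt(\kappa)$ is a negative integer. By (C) applied to $f\otimes\chi$, the value $L_p(f\otimes\chi,\kappa)$ vanishes if and only if
\[ L_p\bigl(f^*\otimes\overline{\chi},\,\overline{\chi}(p)\alpha/\psi(p),\,\kappa^*\bigr)=0. \]
In this case we may replace $(f,\alpha,\kappa)$ by $(f^*,\alpha/\psi(p),\kappa^*)$. So in both proofs below we assume that $\wt(\kappa)$ is not a non-negative integer.

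\subsection{The case of prime power conductor}

\begin{Thm}\label{thm:power}
Let $\kappa$ be a non-critical character and let $\ell\ne p$ be a prime.
\begin{enumerate}[$(1)$]
\item Assume that $\ell=2$ or $3$. Then $L_p(f\otimes\chi,\kappa)\ne0$ for all but finitely many primitive characters $\chi$ of $\ell$-power conductor.
\item Assume that $\ell\ge5$. Then for all but finitely many such $\chi$ there is an even character $\theta$ mod $\ell$ with $L_p(f\otimes\chi\theta,\kappa)\ne0$.
\end{enumerate}
\end{Thm}

\begin{proof}
We first shorten the sum (\ref{eq:birch}) by the trace argument of Washington \cite{Wa} and Sinnott \cite{Si}. Put $\ell^*=\ell$ if $\ell$ is odd and $\ell^*=4$ if $\ell=2$. Call $\chi$ \emph{exceptional} if $L_p(f\otimes\chi\theta,\kappa)=0$ for all even characters $\theta$ mod $\ell^*$. For $\ell\le3$ the only such $\theta$ is trivial. So both assertions say that only finitely many $\chi$ are exceptional.

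We enlarge $E$ so that it contains the $\ell^*$-th roots of unity. Let $m=\ell^e$ be the number of roots of unity of $\ell$-power order in $E$, and put $\zeta=e^{2\pi i/m}$. A root of unity $\xi\notin E$ of $\ell$-power order has minimal polynomial $X^{\ell^j}-\xi^{\ell^j}$ over $E$ for some $j\ge1$. Hence its trace to $E$ is zero.

Let $\chi$ be exceptional of conductor $q=\ell^n$, where $n\ge2e$ is large enough for Proposition \ref{prop:birch}. Put $\epsilon=\chi(-1)\kappa(-1)$ and let $y$ be prime to $\ell$. The sum (\ref{eq:birch}) vanishes for each $\chi\theta$. Multiply it by $\theta(y)$ and add over $\theta$. This leaves the terms with $a\equiv\pm y\bmod\ell^*$. The summand $\overline{\chi}(a)\lambda^\epsilon(a/q)$ is even in $a$, so
\begin{equation}\label{eq:wild}
\sum_{\substack{a\bmod q\\ a\equiv1\bmod\ell^*}}\overline{\chi}(a)\,\lambda^\epsilon(ay/q)=0.
\end{equation}
The sum runs over a cyclic $\ell$-group. Since $\chi$ is primitive, it is injective on this group. Thus $\chi(a)\in E$ if and only if $a^m\equiv1\bmod q$, that is, $a=1+jq/m$ with $j$ taken mod $m$. On these elements
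\[ \overline{\chi}(1+jq/m)=\zeta^{-y_*j} \]
for some $y_*=y_*(\chi)\in(\Z/m\Z)^\times$. The values of $\lambda^\epsilon$ lie in $E$, so the trace of (\ref{eq:wild}) to $E$ gives
\[ \sum_{j\bmod m}\zeta^{-y_*j}\,\lambda^\epsilon\Bigl(\frac{y}{q}+\frac{jy}{m}\Bigr)=0. \]
Let $\Psi$ be the symbol of Lemma \ref{lem:nondeg} (1). For $y\equiv y_*\bmod m$, we take $jy$ as the summation variable. By (\ref{eq:rules}), the last equation then reads $\lambda_\Psi(y/q)=0$.

Suppose that there are infinitely many exceptional characters. Infinitely many of them have the same $\epsilon$ and the same $y_*$. Their conductors form an infinite set $\cQ$ of powers of $\ell$. Proposition \ref{prop:limit} shows that $\Psi$ is degenerate, which contradicts Lemma \ref{lem:nondeg} (1).
\end{proof}

Since the exceptional sets in (1) are finite, the non-vanishing holds simultaneously for any finite collection of data $(f,p,\alpha,\kappa)$ with $p\ne\ell$. As an example, take an elliptic curve over $\Q$ with good supersingular reduction at $p\ge3$, and an integer $n\ne1$. Then both of its $p$-adic $L$-functions are non-zero at $s=n$ after twisting by all but finitely many characters of $2$-power conductor.

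\begin{Rem}\label{rem:comp}
We list the conditions under which the other approaches known to us apply. Rohrlich's theorem \cite{Ro1,Ro2} allows every prime $\ell$. It concerns complex values, and so requires
\[ \wt(\kappa)\in\{0,\dots,k-2\}. \]
Non-vanishing modulo $p$ of twisted critical values was studied by Ash and Stevens \cite{AS}. See also the recent preprint \cite{Cu} on cyclotomic towers, where the primes $2$ and $3$ are special as well. Such a result passes to a non-critical $\kappa$ by a congruence when
\[ v_p(\alpha)=0, \]
and it needs a hypothesis on the reduction of the modular symbol. In this ordinary case, twists of $p$-power conductor are covered by Rohrlich's theorem and Weierstrass preparation. Theorem \ref{thm:power} assumes only
\[ v_p(\alpha)<k-1\quad\text{and}\quad\wt(\kappa)\notin\{0,\dots,k-2\}. \]

Our proof gives no bound for the exceptional conductors, so it does not decide the non-vanishing of any single prescribed value. Nor do we obtain assertion (1) for $\ell\ge5$. There the trace of a single sum (\ref{eq:birch}) involves the cusps $\eta y/q$ for all $(\ell-1)$-th roots of unity $\eta\in\Z_\ell$, and Step 1 controls only $\eta=\pm1$.
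\end{Rem}

\subsection{The case of prime conductor}

\begin{Thm}\label{thm:prime}
Let $\kappa$ be a non-critical character and let $\sigma=\pm1$. Then
\[ \#\{\chi\bmod q\mid \chi\ \text{primitive},\ \chi(-1)=\sigma,\ L_p(f\otimes\chi,\kappa)\ne0\}\longrightarrow\infty \]
as $q\to\infty$ through the primes.
\end{Thm}

\begin{proof}
Put $\epsilon=\sigma\kappa(-1)$. Let $S_q$ be the set of characters mod $q$, the principal one allowed, for which the sum (\ref{eq:birch}) with this $\epsilon$ is non-zero. All of them have parity $\sigma$, because $\lambda^\epsilon(-r)=\sigma\lambda^\epsilon(r)$. If the theorem fails, then by Proposition \ref{prop:birch} the number $\#S_q$ is bounded on an infinite set $\cQ$ of primes $q\nmid Np(p+1)$.

The set $S_q$ is stable under $\Gal(\overline{\Q}_p/E)$. So for $q\in\cQ$ and $\chi\in S_q$, the values of $\chi$ have bounded degree over $E$. Only finitely many roots of unity have this property. Hence there is $D\ge1$ with $\chi^D=1$ for all these $\chi$.

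Put $M=(p+1)^D$. Then $\chi(M)=1$ for all $\chi\in S_q$, and Fourier inversion on $(\Z/q\Z)^\times$ gives
\[ \lambda^\epsilon(My/q)=\lambda^\epsilon(y/q)\qquad(q\in\cQ,\ q\nmid y). \]
By (\ref{eq:rules}), the symbol $\Psi=\Phi^\epsilon-\kappa^*(M)^{-1}\delta_M\Phi^\epsilon$ satisfies (\ref{eq:hyp}) with $m=1$. It is degenerate by Proposition \ref{prop:limit}, which contradicts Lemma \ref{lem:nondeg} (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} Y. Amice, Interpolation $p$-adique, Bull. Soc. Math. France 92 (1964), 117--180.

\bibitem{AC} M. Asakura and M. Chida, A numerical approach toward the $p$-adic Beilinson conjecture for elliptic curves over $\Q$, arXiv:2003.08888.

\bibitem{AS} A. Ash and G. Stevens, Modular forms in characteristic $\ell$ and special values of their $L$-functions, Duke Math. J. 53 (1986), 849--868.

\bibitem{BD} M. Bertolini and H. Darmon, Kato's Euler system and rational points on elliptic curves I: a $p$-adic Beilinson formula, Israel J. Math. 199 (2014), 163--188.

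\bibitem{Br} F. Brunault, R\'egulateurs $p$-adiques explicites pour le $K_2$ des courbes elliptiques, Publ. Math. Besan\c{c}on (2010), 29--57.

\bibitem{Cu} \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, preprint (2026), arXiv:2612.21606.

\bibitem{Le} C. Lech, A note on recurring series, Ark. Mat. 2 (1953), 417--421.

\bibitem{MTT} B. Mazur, J. Tate and J. Teitelbaum, On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer, Invent. Math. 84 (1986), 1--48.

\bibitem{No} A. C. Nordentoft, A note on additive twists, reciprocity laws and quantum modular forms, Ramanujan J. 56 (2021), 151--162.

\bibitem{PR} B. Perrin-Riou, Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques, Ast\'erisque 229 (1995).

\bibitem{PS} R. Pollack and G. Stevens, Overconvergent modular symbols and $p$-adic $L$-functions, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 44 (2011), 1--42.

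\bibitem{Ro1} D. E. Rohrlich, On $L$-functions of elliptic curves and cyclotomic towers, Invent. Math. 75 (1984), 409--423.

\bibitem{Ro2} D. E. Rohrlich, $L$-functions and division towers, Math. Ann. 281 (1988), 611--632.

\bibitem{Sh1} G. Shimura, Introduction to the arithmetic theory of automorphic functions, Princeton University Press, 1971.

\bibitem{Sh2} G. Shimura, On the periods of modular forms, Math. Ann. 229 (1977), 211--221.

\bibitem{Si} W. Sinnott, On a theorem of L. Washington, Ast\'erisque 147--148 (1987), 209--224.

\bibitem{Wa} L. C. Washington, The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension, Invent. Math. 49 (1978), 87--97.

\end{thebibliography}

\end{document}
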